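\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\hol}{\pi_{\mathrm{hol}}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Winding numbers and periods of hyperbolic manifolds]{Winding numbers on Shimura varieties and periods of hyperbolic manifolds}
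\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a modular curve, the integral of a rational harmonic $1$-form between two CM points is a coordinate of an algebraic point of the Jacobian. We prove a counterpart for closed congruence hyperbolic manifolds of simple type and dimension $n\ge4$. The integral between two special points in the same genus is an Abel--Jacobi invariant of Heegner divisors on Shimura varieties of dimension $n-1$. This follows from a converse to the modularity of winding numbers: every rational mixed mock cusp form of weight at least $5/2$, whose shadow is built from unary theta series and cusp forms, is a generating series of winding numbers on such Shimura varieties.
\end{abstract}

\maketitle

\section{Introduction}

Two CM points $z,z'$ on a modular or Shimura curve define an algebraic point of the Jacobian. Its real coordinates are the integrals from $z$ to $z'$ of harmonic $1$-forms with rational periods. Bruinier, Funke, Imamo\u{g}lu and Li \cite{BFIL} studied a modular object attached to the same divisor. The winding numbers of closed geodesics around $z$ and $z'$ form a mixed mock modular form of weight $3/2$, which they relate to the Shintani lift of a differential of the third kind and to the indefinite theta functions of Zwegers \cite{Zw2}.

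Such integrals also make sense when there is no algebraic cycle in sight. Darmon and Logan \cite{DL} and G\"artner \cite{Ga} integrate over chains bounded by real tori in Hilbert modular and quaternionic varieties, and conjecture that the result is again the logarithm of an algebraic point. Their spaces belong to quadratic forms in three variables. Here we prove that the corresponding integrals for quadratic forms in five or more variables do come from algebraic geometry.

The simplest case is that of real hyperbolic manifolds. Let $F\neq\Q$ be totally real, and let $V$ be a quadratic space over $F$ which has signature $(n,1)$ at one real place and is positive definite at the others. Let $\Gamma=\SO(V)^+\cap K$ be a torsion-free congruence subgroup, where $K\subset\SO(V)(\A_f)$ is open and compact and $+$ indicates the identity component at infinity. Then $M=\Gamma\backslash\Hb^n$ is a closed hyperbolic manifold. A point of $M$ is \emph{special} if it is represented by a vector $e\in V$ in the forward cone. Fix a lattice $L\subset V$. Two special points are \emph{in the same genus} if they have representatives with $e'\in\Gamma e+NL$ for every integer $N\geq1$.

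\begin{thm}\label{thm:hyp}
Let $n\ge4$, let $\alpha$ be a harmonic $1$-form on $M$ with rational periods, and choose a path between two special points $z,z'$ in the same genus. Then there are
\begin{itemize}
\item a finite morphism $Y\to X$ of smooth projective varieties over $\overline\Q$, where $X$ is a finite disjoint union of Shimura varieties for $\SO(2,n-1)$ and $Y$ is a disjoint union of Heegner divisors,
\item a class $C\in H_{n-1}(X,Y;\Q)$, and
\item a holomorphic $(n-1)$-form $\Omega$ on $X$ whose real part has rational periods,
\end{itemize}
such that
\[
\int_z^{z'}\alpha=\Re\int_C\Omega .
\]
In particular, $\int_z^{z'}\alpha$ is a quotient of periods in the sense of \cite{KZ}.
\end{thm}

Modulo $\Q$, the right hand side is a value of the extension class of the mixed Hodge structure $H^{n-1}(X,Y)$, see Section~\ref{ss:shimura}. No map between $M$ and $X$ is involved. The two spaces are linked by a generating series of winding numbers, which turns out to be the same on both.

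To describe the relevant series, take $F=\Q$ for a moment. We call a real-analytic modular form $\Phi$ of weight $k$ a \emph{mock cusp form} if at every cusp it has an expansion
\[
\Phi=\sum_{t>0}c(t)q^t+\sum_iR_i\,h_i,
\]
where the $R_i$ are non-holomorphic Eichler integrals of unary theta series of weight $3/2$, and the $h_i$ are cusp forms of weight $k-1/2$. An example is a completed mock theta function times a cusp form which cancels its poles. Section~\ref{ss:mock} gives the definition over any totally real field, together with the notion of rationality.

\begin{thm}\label{thm:intro}
Let $\Phi$ be a rational mock cusp form of weight $k\ge5/2$ over a totally real field. Then there is a finite disjoint union $X$ of Shimura varieties for $\SO(2,2k-2)$, and a rational chain $C$ in $X$ with boundary on Heegner divisors, such that
\[
c(t)=C\cdot Z(t)\qquad\text{and}\qquad
\hol(\Phi)=\sum_{t\gg0}\Big(\Re\int_C\Omega_t\Big)q^t .
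\]
Here $\hol$ is the holomorphic projection, the $Z(t)$ are weighted totally real special cycles, and $\Omega_t$ is a holomorphic form of top degree whose real part is Poincar\'e dual to $Z(t)$.
\end{thm}

The cycles $Z(t)$ take the place of closed geodesics, and $C\cdot Z(t)$ is their winding number around $\partial C$. Besides Theorem~\ref{thm:hyp}, we deduce its analogue in arbitrary signature (Corollary~\ref{cor:darmon}) and a statement about quadratic shifted convolution sums (Theorem~\ref{thm:sum}).

\begin{rmk}
We do not treat quadratic spaces of dimension $3$ or $4$, and so do not prove the conjecture of Darmon and Logan. Nor do we show that any individual invariant is irrational. Theorem~\ref{thm:hyp} uses the theorem of Bergeron, Millson and Moeglin \cite{BMM} that totally geodesic hypersurfaces span $H^1(M,\Q)$, which rests on Arthur's classification. That theorem is not needed when $\alpha$ is dual to a combination of such hypersurfaces, and it is not used elsewhere.
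\end{rmk}

Integrals of the Kudla--Millson form \cite{KM} over chains with boundary have been used to prove mock modularity in \cite{FM,FK,BFIL}, and by Christensen \cite{Ch1,Ch2} for linking numbers in hyperbolic manifolds. Proposition~\ref{prop:wind} is a computation of this kind. Our main concern is the opposite direction, from a mock modular form to a chain. In signature $(2,r)$ the theta lift is that of Oda \cite{Oda}. The idea of comparing periods on different spaces through the rationality of Fourier coefficients goes back to Shimura \cite{Sh}, and Bruinier and Ono \cite{BO} connected harmonic Maass forms with Heegner divisors on curves. A conjectural $p$-adic theory in arbitrary signature is proposed in \cite{DGL}.

The main difficulty is that a cycle on a Heegner divisor with the desired theta lift need not bound in $X$. The obstruction comes from holomorphic forms of degree $\dim X-1$. We remove it with a Hecke operator which fixes the theta kernel and annihilates all these forms (Proposition~\ref{prop:hecke}).

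Section~\ref{sec:setup} fixes the notation, and Section~\ref{sec:main} contains the proof of Theorem~\ref{thm:intro}. In Section~\ref{sec:indef} we apply it to indefinite theta functions and obtain Theorem~\ref{thm:hyp}. The last section is about mock theta functions over $\Q$.

\section{Setup}\label{sec:setup}

\subsection{Mock cusp forms}\label{ss:mock}
Let $F$ be a totally real field of degree $d$ with adele ring $\A$. We write $t_1,\dots,t_d$ for the real images of $t\in F$. For $\tau=u+iv\in\Hb^d$, put $q^t=\exp(2\pi i\sum_jt_j\tau_j)$.

Modular forms have parallel weight $k\in\frac12\Z$ and arbitrary congruence level. We also view them as functions on $\SL_2(F)\backslash\Mp_2(\A)$, so that $\Mp_2(\A_f)$ acts on them by translation. The space $S_k$ of holomorphic cusp forms is a unitary admissible representation of this group. If $\Phi$ has weight $k$ and moderate growth, then $\hol(\Phi)\in S_k$ is defined by $\langle\hol(\Phi),g\rangle=\langle\Phi,g\rangle$ for all $g\in S_k$.

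Call $a\in F$ \emph{almost totally positive} if $a_1<0$ and $a_j>0$ for $j>1$. Put
\[
\rho(\xi)=-\tfrac12\sgn(\xi)\erfc(\sqrt{2\pi}\,|\xi|),
\]
so that $\rho'(\xi)=\sqrt2e^{-2\pi\xi^2}$ for $\xi\ne0$. For almost totally positive $a$ and a Schwartz function $\lambda$ on $\A_f$, define
\begin{equation}\label{eq:R}
R_{a,\lambda}(\tau)=\sum_{x\in F}\lambda(x)\,\rho\big(\sqrt{2|a_1|v_1}\,x_1\big)\,q^{ax^2}.
\end{equation}
Its image under the lowering operator in $\tau_1$ is a unary theta series.

A \emph{mock cusp form} of weight $k$ is a real-analytic modular form $\Phi$ of weight $k$ and moderate growth such that $\Phi$, and each of its translates, has the shape
\begin{equation}\label{eq:shape}
\sum_{t\gg0}c(t)q^t+\sum_{i}R_{a_i,\lambda_i}\,h_i,\qquad h_i\in S_{k-1/2},
\end{equation}
where the second sum is finite. We call the second sum the non-holomorphic part. In it the coefficient of each $q^t$ tends to $0$ as $v_1\to\infty$. Hence the $c(t)$ are determined by $\Phi$, and a holomorphic mock cusp form is a cusp form. We call $\Phi$ \emph{rational} if it has an expansion \eqref{eq:shape} in which the $c(t)$, the values of the $\lambda_i$ and the coefficients of the $h_i$ lie in $\Q$.

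\subsection{Locally symmetric spaces and relative cycles}\label{ss:cycles}
Let $(V,Q)$ be a non-degenerate quadratic space of dimension $m$ over $F$, with signatures $(p_j,r_j)$. Put $r=\sum r_j$ and $G=\SO(V)$. Let $D=D_V$ be the product over $j$ of the spaces of oriented negative $r_j$-planes, where the factor is a point if $r_j=0$. For a neat open compact subgroup $K\subset G(\A_f)$, let
\[
X=X_K=G(F)\backslash D\times G(\A_f)/K .
\]

Suppose that $e\in V$ and that $a=Q(e)$ is almost totally positive. Let $W=e^\perp$ and $H=\SO(W)$. Adding the oriented line $\R e$ at the first real place embeds $D_W$ in $D$. For $b\in G(\A_f)$ and an open compact subgroup $K_H\subset H(\A_f)\cap bKb^{-1}$, we obtain a map
\[
i_b:Y=H(F)\backslash D_W\times H(\A_f)/K_H\longrightarrow X,\qquad[z,y]\mapsto[z,yb].
\]
A \emph{relative cycle} is a finite smooth $r$-chain $C$ in $X$ with rational coefficients, together with finitely many data $(e_\nu,b_\nu,Y_\nu)$ as above and rational $(r-1)$-cycles $c_\nu$ in $Y_\nu$, such that
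\[
\partial C=\sum_\nu(i_{b_\nu})_*c_\nu .
\]
It defines a class in $H_r(X,\bigsqcup Y_\nu;\Q)$, the homology of the mapping cone. Closed cycles are relative cycles with no boundary data.

Let $\Sc(V)$ be the space of Schwartz functions on $V(\A_f)$, with $(b\phi)(x)=\phi(b^{-1}x)$. We call $\phi\in\Sc(V)$ \emph{rational} if its values lie in $\Q$. It is \emph{odd along $\partial C$} if for each $\nu$ there is a finite place at which the reflection in $e_\nu$ sends $b_\nu\phi$ to $-b_\nu\phi$.

\subsection{Shimura varieties and periods}\label{ss:shimura}
We say that $V$ is \emph{of Shimura type} if it has signature $(2,m-2)$ at the first real place and is positive definite at the others. Then $X$ is a smooth quasi-projective variety of dimension $r=m-2$ over $\overline\Q$, and it is projective if $F\ne\Q$. The space $W$ is also of Shimura type, and $i_b$ is a finite morphism over $\overline\Q$ onto a Heegner divisor.

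For $j\ge1$, the \emph{extremal part} of $H^j(X,\C)$ is the sum of the components of types $(j,0)$ and $(0,j)$ in Deligne's splitting of the mixed Hodge structure \cite{De}. It consists of the classes of forms $\Omega+\overline{\Omega'}$, where $\Omega,\Omega'$ are holomorphic $j$-forms on a smooth compactification $\overline X$. Such a class vanishes only if $\Omega=\Omega'=0$. The projection onto the extremal part commutes with pull-backs and with Hecke operators.

Let $Y=\bigsqcup Y_\nu$, and consider the exact sequence of mixed Hodge structures
\[
H^{r-1}(X)\to H^{r-1}(Y)\to H^r(X,Y)\to H^r(X)\to H^r(Y).
\]
A holomorphic $r$-form $\Omega$ on $\overline X$ vanishes on $Y$, and so defines a class in $H^r(X,Y;\C)$. This is the only lift of $[\Omega]$ to the $r$-th step of the Hodge filtration, because $\dim Y=r-1$. If $\Re\Omega$ has rational periods, then
\[
\Re\int_C\Omega\ \bmod\Q
\]
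depends only on the classes of the $c_\nu$. It measures the difference between the Hodge lift of $[\Re\Omega]$ and a rational lift, and is therefore a value of the extension class \cite{Ca}. We call it an \emph{Abel--Jacobi invariant} of $Y\to X$. For $r=1$ these are the usual real coordinates on the Jacobian.

The number $\Re\int_C\Omega$ is a quotient of periods. Indeed, write $\Re\Omega$ as a linear combination of the forms $\omega_i$ and $\overline{\omega_i}$, where the $\omega_i$ are a $\overline\Q$-basis of the regular $r$-forms on $\overline X$. These forms are linearly independent in $H^r(X,\C)$. Since $\Re\Omega$ has rational periods, the coefficients lie in the field generated by the periods of the $\omega_i$ and their conjugates. Finally, each $\int_C\omega_i$ is a period, and the ring of periods is stable under conjugation.

\section{Theta series and the main result}\label{sec:main}

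\subsection{Schwartz forms and theta functions}
Let $\Ec=\bigoplus\Ec_j$ be the tautological oriented bundle of rank $r$ on $D$, with the metric $|s|^2=-2Q(s)$ on each summand and its natural connection. By orthogonal projection, a vector $x\in V\otimes_\Q\R$ gives a section $s_x$ of $\Ec$. Let $U=U_V$ be the Mathai--Quillen Thom form of $\Ec$, scaled so that its restriction to a fiber is $2^{r/2}e^{-2\pi|s|^2}ds$. Then $e^{-2\pi\operatorname{tr}Q(x)}s_x^*U$ is the Kudla--Millson Schwartz form, up to a constant \cite{Br}.

For $\phi\in\Sc(V)^K$, define a closed $r$-form on $X$ by
\[
\theta(\tau,\phi)=\theta_V(\tau,\phi)=\sum_{x\in V}\phi(b^{-1}x)\,s^*_{\sqrt v\,x}U\;q^{Q(x)}\qquad\text{at the point }[z,b].
\]
It is modular of weight $m/2$ in $\tau$, and $\phi\mapsto\theta(\tau,\phi)$ intertwines the Weil representation $\omega$ of $\Mp_2(\A_f)$ with translation \cite{KM}. For an $r$-chain $C$ we set
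\[
I(C,\phi)=\int_C\theta(\tau,\phi).
\]
If $x\in V$ is non-zero, then $s_x$ has a zero only when $Q(x)\gg0$. For $t\gg0$, the \emph{special cycle} $Z(t,\phi)$ is the sum of the co-oriented zero loci of the $s_x$ with $Q(x)=t$, with weights $\phi(b^{-1}x)$.

We will need the subspace
\[
\Sc_0(V)=\{\phi\in\Sc(V):(\omega(g')\phi)(0)=0\text{ for all }g'\in\Mp_2(\A_f)\}.
\]
It contains every function which is odd under a local reflection, since reflections commute with $\omega$. It is spanned by rational functions. To see this, note that the big Bruhat cell is dense, so that $\phi\in\Sc_0(V)$ if and only if $\int\phi(x)\psi(Q(x))\,dx=0$ for all characters $\psi$ of $\A_f$. This says that the push-forward of $\phi(x)dx$ under $Q$ is zero, which is a system of rational linear conditions.

\subsection{Winding numbers}
Let $e$, $a$, $W$, $Y$ be as in Section~\ref{ss:cycles}, and let $c$ be an $(r-1)$-cycle in $Y$. Write a $K_H$-invariant function $\phi$ as $\sum_i\lambda_i\otimes\phi_i'$ according to $V=Fe\oplus W$, with $K_H$-invariant $\phi'_i$. We define
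\[
N(c,\phi)=\sum_iR_{a,\lambda_i}\;I(c,\phi'_i),
\]
where $I(c,\phi_i')$ is formed with $\theta_W$. This expression is linear in $\phi$.

\begin{prop}\label{prop:wind}
Let $C$ be a relative cycle, and let $\phi\in\Sc(V)^K$ be odd along $\partial C$. Then
\[
I(C,\phi)=\phi(0)\int_Cs_0^*U+\sum_{t\gg0}\big(C\cdot Z(t,\phi)\big)q^t+\sum_\nu N(c_\nu,b_\nu\phi).
\]
The intersection numbers $C\cdot Z(t,\phi)$ are rational if $\phi$ is rational.
\end{prop}

\begin{proof}
Let $\theta_t(v)$ be the coefficient of $q^t$ in $\theta(\tau,\phi)$, and let $\iota_j$ be contraction with the radial vector field of $\Ec_j$. Since $U$ is closed, Cartan's formula gives
\begin{equation}\label{eq:cartan}
v_j\frac{\partial}{\partial v_j}\theta_t(v)=\frac12\,d\sum_{Q(x)=t}\phi(b^{-1}x)\,s^*_{\sqrt v\,x}(\iota_jU).
\end{equation}
In particular, the integral of $\theta_t(v)$ over a closed cycle does not depend on $v$. This applies to $\theta_W$ and the $c_\nu$.

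Over $D_W$, the bundle $\Ec$ with its connection is the sum of the trivial line $\R e$ and the tautological bundle of $W$. If $\xi$ is the unit coordinate on this line, then $U=\sqrt2e^{-2\pi\xi^2}d\xi\wedge U_W$ there. For a vector $xe+x'$ with $x\in F$ and $x'\in W$, the scaled section has the constant coordinate $\xi=\sqrt{2|a_1|v_1}\,x_1$. So $d\xi$ pulls back to zero. It follows that the pull-back of $\frac12\iota_jU$ to $D_W$ vanishes for $j>1$, and for $j=1$ equals
\[
\tfrac12\xi\sqrt2e^{-2\pi\xi^2}\,s^*_{\sqrt v\,x'}U_W
=\Big(v_1\frac{\partial}{\partial v_1}\rho(\xi)\Big)\,s^*_{\sqrt v\,x'}U_W .
\]
By \eqref{eq:cartan} and Stokes' theorem, the coefficient of $q^t$ in $I(C,\phi)-\sum_\nu N(c_\nu,b_\nu\phi)$ is independent of $v$. It is therefore the limit of $\int_C\theta_t(v)$ as $v_1=\dots=v_d\to\infty$.

On a lift of a simplex of $C$, only finitely many of the sections $s_x$ occurring in $\theta_t$ have length at most $1$ somewhere. By Gaussian decay, the sections without a zero on the simplex contribute nothing to the limit. If $s_x$ vanishes at a point of $Y_\nu$, then $x$ is orthogonal to $e_\nu$, and its weight is zero by oddness. Thus $Z(t,\phi)$ does not meet $\partial C$. After a homotopy fixing $\partial C$, which does not change $I(C,\phi)$, we may assume that $C$ meets $Z(t,\phi)$ transversally and in the interiors of simplices. As $U$ has fiber integral $1$, each intersection point contributes its weighted sign to the limit. The vector $x=0$ gives the first term of the formula.
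\end{proof}

In particular, if $c$ is a closed cycle and $\phi\in\Sc_0(V)$, then $I(c,\phi)$ is a cusp form. Its coefficients are rational when $c$ and $\phi$ are.

\subsection{Harmonic forms}
For $g\in S_{m/2}$, let $\Theta(g,\phi)=\langle\theta(\cdot,\phi),g\rangle$. Define forms $\alpha_t(\phi)$ by
\[
\hol\big(\theta(\cdot,\phi)\big)=\sum_{t\gg0}\alpha_t(\phi)\,q^t .
\]
Each $\alpha_t(\phi)$ is a finite linear combination of forms $\Theta(g,\phi)$, and
\begin{equation}\label{eq:proj}
\hol\big(I(C,\phi)\big)=\sum_{t\gg0}\Big(\int_C\alpha_t(\phi)\Big)q^t .
\end{equation}
If $\phi$ is rational, then $\alpha_t(\phi)$ is real, because $\overline{\theta(\tau,\phi)}=\theta(-\overline\tau,\phi)$. If moreover $\phi\in\Sc_0(V)$, then the period of $\alpha_t(\phi)$ over a closed cycle $c$ is $c\cdot Z(t,\phi)$. So $\alpha_t(\phi)$ is Poincar\'e dual to $Z(t,\phi)$.

The next lemma is essentially known from the work of Kudla--Millson and Oda. We include the short argument.

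\begin{lemma}\label{lem:harm}
The form $\Theta(g,\phi)$ is closed and coclosed. If $V$ is of Shimura type and $m\ge4$, then $\Theta(g,\phi)=\Omega+\overline{\Omega'}$ with holomorphic $r$-forms $\Omega,\Omega'$ on $\overline X$.
\end{lemma}

\begin{proof}
At a real place of signature $(p,r')$ we use the Fock model $\C[z_1,\dots,z_p,w_1,\dots,w_{r'}]$, see \cite[\S7]{KM}. Up to a constant, the Kudla--Millson form at the base point is
\[
\bigwedge_{\mu=1}^{r'}\Big(\sum_{i=1}^pz_i\,\omega_{i\mu}\Big),
\]
where the $\omega_{i\mu}$ are the standard basis of the cotangent space. The tangent vector dual to $\omega_{i\mu}$ acts by a combination of $z_iw_\mu$ and $\partial^2/\partial z_i\partial w_\mu$. The raising operator of $\Mp_2(\R)$ is a non-zero multiple of $P=\sum z_i^2$ plus a multiple of $\sum\partial^2/\partial w_\mu^2$.

A polynomial which is divisible by $P$ and has degree at most one in $w$ therefore lies in the image of the raising operator. Its theta series is orthogonal to holomorphic cusp forms. The codifferential of the displayed form is a combination of the terms $Pw_\mu\bigwedge_{\mu'\ne\mu}(\sum_iz_i\omega_{i\mu'})$. This proves the first claim.

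For $V$ of Shimura type, the component of Hodge type $(l,r-l)$ is a multiple of $(z_1-iz_2)^l(z_1+iz_2)^{r-l}$. This is divisible by $P$ if $0<l<r$. Hence only the types $(r,0)$ and $(0,r)$ occur in $\Theta(g,\phi)$. As $r\ge2$, both components are closed, so they are holomorphic and antiholomorphic respectively.

If $F\ne\Q$ we are done. Let $F=\Q$. The smaller members of the Witt tower of $V$ have $p\le1$, so their joint harmonics have weight at most $3/2$. By \cite{Ho}, the holomorphic discrete series of weight $m/2\ge2$ does not lift to them. By the tower property \cite{Ra}, $\Omega$ and $\Omega'$ are cusp forms. They are thus square integrable, and extend to $\overline X$.
\end{proof}

\subsection{The main theorem}
The precise form of Theorem~\ref{thm:intro} is the following.

\begin{thm}\label{thm:main}
Let $m\ge5$, and let $\Phi$ be a rational mock cusp form of weight $m/2$. Then there are finitely many spaces $V_j$ of Shimura type and dimension $m$, relative cycles $C_j$, and rational functions $\phi_j\in\Sc_0(V_j)$ which are odd along $\partial C_j$, such that
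\[
\Phi=\sum_jI(C_j,\phi_j).
\]
\end{thm}

To obtain Theorem~\ref{thm:intro}, let $X$ be the disjoint union of the Shimura varieties involved and let $C=\sum C_j$. On the $j$-th piece take $Z(t)=Z(t,\phi_j)$, and define $\Omega_t$ by $\Re\Omega_t=\alpha_t(\phi_j)$, using Lemma~\ref{lem:harm}. The two formulas then follow from Proposition~\ref{prop:wind} and \eqref{eq:proj}.

\begin{cor}\label{cor:darmon}
Let $V$ have dimension $m\ge5$ and arbitrary signatures. Let $C$ be a relative cycle such that the Euler form $s_0^*U_{W_\nu}$ has integral zero over each $c_\nu$, and let $\phi$ be rational and odd along $\partial C$. Then there are data $V_j,C_j,\phi_j$ as in Theorem~\ref{thm:main} such that
\[
\int_C\alpha_t(\phi)=\sum_j\int_{C_j}\alpha_t(\phi_j)\qquad\text{for all }t\gg0 .
\]
In particular these integrals are quotients of periods, and modulo $\Q$ they are Abel--Jacobi invariants of Heegner divisors.
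\end{cor}

\begin{proof}
By Proposition~\ref{prop:wind} for $W_\nu$, all the forms $I(c_\nu,\phi')$ are cusp forms. Applying the proposition to $\phi$ and its translates under $\omega$, we see that $I(C,\phi)$ is a rational mock cusp form. Now use Theorem~\ref{thm:main} and \eqref{eq:proj}.
\end{proof}

For $m=3$ and signatures $(2,1)$ or $(3,0)$, the $Y_\nu$ are the real tori of \cite{DL,Ga}. In this sense the corollary is a higher-dimensional analogue of their conjectures.

\subsection{Closed cycles}
We first realize all cusp forms by closed cycles.

\begin{prop}\label{prop:span}
Let $n\ge4$. Every $h\in S_{n/2}$ is a finite sum of forms $I(c,\phi)$, where $W$ is of Shimura type and dimension $n$, the function $\phi\in\Sc_0(W)$ is rational, and $c$ is a closed cycle with complex coefficients. If $h$ has rational coefficients, the cycles can be taken rational.
\end{prop}

\begin{proof}
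The last assertion follows from the first by linear algebra. The forms $I(c,\phi)$ span an $\Mp_2(\A_f)$-submodule of $S_{n/2}$. Suppose that it is proper. Then it is orthogonal to the holomorphic vectors $g$ of some irreducible cuspidal representation $\pi$ of weight $n/2$. For these $g$ and all $\phi\in\Sc_0(W)$, the form $\Theta(g,\phi)$ is exact. By Lemma~\ref{lem:harm} and Section~\ref{ss:shimura} it is zero.

The map $\phi\mapsto(\omega(\cdot)\phi)(0)$ embeds $\Sc(W)/\Sc_0(W)$ in a principal series with exponent $n/2-1\ge1$. The unramified components of $\pi$ are unitary and infinite-dimensional, so they have exponent less than $1$. Hence $\pi_f$ is not a quotient of $\Sc(W)/\Sc_0(W)$, and $\Theta(g,\phi)=0$ for all $\phi\in\Sc(W)$. We will find a space $W$ for which this is false.

\emph{Choice of $W$.} Choose $t\gg0$ such that the $t$-th Fourier coefficient does not vanish on $\pi$. Choose a finite place $v_0$ at which $\pi$ is an irreducible principal series. For even $n$, any unramified place with non-zero Hecke eigenvalue will do. For odd $n$, almost any place will do, since $\pi$ is not generated by unary theta series. Take $\delta\in F^\times$ which has sign $(-1)^n$ at the first real place, is positive at the others, and is not a square at $v_0$.

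By the classification of quadratic forms, there is a space $W$ of Shimura type and determinant $\delta$ with
\[
W_v\cong\langle1,-1,t,1,\dots,1,-t\delta\rangle\qquad\text{for all finite }v\ne v_0 .
\]
The Hasse invariant at $v_0$ is determined by the product formula. Whatever its value, $W_{v_0}$ is isotropic, since $n\geq4$ and $\delta$ is not a square there.

Let $\psi_t$ denote the character of the upper unipotent subgroup attached to $t$. If $W_v$ contains $\langle1,-1,t\rangle$, then every unitary $\psi_t$-generic representation has a non-zero local theta lift to $\mathrm O(W_v)$. Indeed, the compact induction of $\psi_t$ is a twisted Jacquet module of $\Sc(W_v)$ along the unipotent radical of the stabilizer of an isotropic line. This applies to $\pi_v$ for $v\neq v_0$. It also applies at $v_0$, with another $t$, because an irreducible principal series is generic for every non-trivial character.

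\emph{Non-vanishing.} As in the proof of Lemma~\ref{lem:harm}, $\pi$ does not lift to the smaller members of the Witt tower of $W$. So the Rallis inner product formula applies; see \cite[Theorem 1.2]{GQT} for $n\le6$ and \cite{Li} for $n>6$. It expresses the inner product of two lifts, up to a non-zero constant, as
\[
L(n/2-1,\pi\times\chi_W)\prod_vZ_v^*,
\]
where $L$ is the standard $L$-function and the $Z_v^*$ are normalized doubling integrals. The $L$-value is non-zero: for $n\geq5$ the Euler product converges, and for $n=4$ it is a twisted adjoint $L$-value at the edge of the critical strip. At a finite place, $Z_v^*$ is non-zero for suitable data exactly when the local lift is non-zero \cite[\S11]{GQT}.

At the real places we take the holomorphic vector of $\pi$. In the Weil representation we take $(z_1-iz_2)^{n-2}$ at the first place and the Gaussian at the others. Then $Z^*_v$ is a non-zero multiple of the integral of the matrix coefficient of one vector against the conjugate of that of the other. Both vectors have weight $n/2$, so the integrand is bi-invariant under the maximal compact subgroup. Each vector is a tensor product of lowest and highest weight vectors, so on $\operatorname{diag}(e^s,e^{-s})$ its matrix coefficient is a power of $\cosh s$. The integral is therefore positive.

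Thus the lift is a non-zero function on $\mathrm O(W)(\A)$. Translating on the left by $\mathrm O(W)(F)$ and absorbing the finite component in $\phi$, we may assume that it is non-zero on the identity component of $\mathrm O(W)(F\otimes\R)$. There it is the coefficient of the holomorphic part of $\Theta(g,\phi)$. This is the required contradiction.
\end{proof}

\subsection{A Hecke operator}
Let $V$ be of Shimura type, and let $\phi\in\Sc(V)$. Choose a finite set $S$ of finite places, containing those above $2$, such that for $v\notin S$ the function $\phi$ has as a factor the characteristic function $\phi_v$ of a self-dual lattice $L_v$. Let $K=K_S\prod_{v\notin S}\SO(L_v)$ be a neat subgroup fixing $\phi$. Let $\Hc$ be the spherical Hecke algebra of $G$ away from $S$, with rational coefficients. It is commutative.

\begin{prop}\label{prop:hecke}
If $m\ge5$, there is $T\in\Hc$ such that $T\phi=\phi$ and $T$ annihilates the extremal part of $H^{r-1}(X_K,\C)$.
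\end{prop}

\begin{proof}
Let $J\subset\Hc$ be the annihilator of $\bigotimes_{v\notin S}\phi_v$. Let $A\subset\Hc$ be the annihilator of the holomorphic $(r-1)$-forms on $\overline X$; it also annihilates their conjugates. It suffices to prove $A+J=\Hc$, for then we can take $T\in A\cap(1+J)$.

The algebra $\Hc/A$ is finite-dimensional, as the forms embed in $H^{r-1}(X,\Q)\otimes\C$. So if $A+J\ne\Hc$, there is a non-zero holomorphic Hecke eigenform $\eta$ of degree $r-1$ with $J\eta=0$. We show in three steps that this is impossible.

\emph{Step 1: the local components of $\eta$.} The form $\eta$ is square integrable, because the invariant metric has at most Poincar\'e growth on a toroidal compactification. The representation $\Pi$ of $G(\A_f)$ generated by $\eta$ is therefore unitary and admissible, hence semisimple. For $v\notin S$, it is a multiple of the irreducible spherical representation $\Pi_v$ of $G(F_v)$ with the eigenvalues of $\eta$.

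In the submodule of $\Sc(V_v)$ generated by $\phi_v$, the spherical vectors form the quotient of the local Hecke algebra by the annihilator of $\phi_v$. Since $J\eta=0$, the eigenvalues of $\eta$ define a character of this quotient. Hence $\Pi_v$ is a subquotient of $\Sc(V_v)$.

\emph{Step 2: operators which annihilate $\Pi$.} Choose a five-dimensional subspace of $V$ of Shimura type. By the Hasse--Minkowski theorem it represents its own determinant. The orthogonal complement in it of a representing vector is a four-dimensional space $V'$ of Shimura type with square determinant. So $V'$ is similar to the norm form of a quaternion algebra $B$, which is split at the first real place and ramified at the others. The group $\Spin(V')=B^1\times B^1$ acts on $V'$ by left and right multiplication, and trivially on $V'^\perp$.

Let $v\notin S$ be a place where $B$ splits, and identify $V'_v$ with $M_2(F_v)$. Every double coset of $\SL_2(\mathcal O_v)$ in $M_2(F_v)$ contains a diagonal matrix. So bi-invariant functions on $M_2(F_v)$ are invariant under transposition. Elements $\mathsf t$ of the spherical Hecke algebra of $\SL_2(F_v)$ are invariant under inverse transposition. It follows that the left and right actions of $\mathsf t$ on bi-invariant functions agree. Writing $\mathsf 1$ for the unit of the spherical algebra, we conclude that
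\begin{equation}\label{eq:delta}
\mathsf t\otimes\mathsf 1-\mathsf 1\otimes\mathsf t
\end{equation}
annihilates $\Sc(V'_v)$. It then annihilates $\Sc(V_v)=\Sc(V'_v)\otimes\Sc(V_v'^\perp)$, and by Step 1 it annihilates $\Pi$.

\emph{Step 3: restriction to surfaces.} Let $\Lc$ be the tautological isotropic line bundle on $D$. The tangent bundle is $\mathcal T_D=\operatorname{Hom}(\Lc,\Lc^\perp/\Lc)$ and the canonical bundle is $\Lc^r$. So a holomorphic $(r-1)$-form is a section of $\mathcal T_D\otimes\Lc^r$. The positive planes in $V'$ form a surface $D'\subset D$ whose components are copies of $\Hb\times\Hb$. On it there is a holomorphic, equivariant and orthogonal splitting
\[
\mathcal T_D|_{D'}=\mathcal T_{D'}\oplus\operatorname{Hom}(\Lc,V'^\perp).
\]
Here $\Lc$ has weight $(1,1)$, and $\mathcal T_{D'}$ is the sum of line bundles of weights $(-2,0)$ and $(0,-2)$. Thus for any $\eta'\in\Pi$, the tangential component of $\eta'$ along $D'$ is a pair of holomorphic automorphic forms on $B^1\times B^1$, of weights
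\[
(r-2,\,r)\qquad\text{and}\qquad(r,\,r-2).
\]
Both are annihilated by the operators \eqref{eq:delta}.

If one of them were non-zero, there would be holomorphic eigenforms on $B^1$ of weights $r$ and $r-2\ge1$ with the same eigenvalues at almost all places. Extend them to $B^\times$, transfer them to $\mathrm{GL}_2$, and take adjoint lifts \cite{GJ}. For weight $l$ this gives an isobaric representation of $\mathrm{GL}_3$ with infinitesimal character $(l-1,0,1-l)$ at the first real place. (For an Eisenstein series it is a sum of three characters.) The two lifts would agree almost everywhere but differ at that place, contradicting strong multiplicity one \cite{JS}.

So the tangential component of every $\eta'\in\Pi$ along $D'$ is zero. Applying this to translates of $\eta$, we see that the tangential component of $\eta$ vanishes along $\gamma D'\times\{b\}$ for all $\gamma\in G(F)$ and $b\in G(\A_f)$. By weak approximation and continuity, the same holds for all $\gamma\in G(F\otimes\R)$. At any point of $D$, the tangent planes of the surfaces $\gamma D'$ through it span the tangent space. Hence $\eta=0$.
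\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The two previous propositions allow us to prescribe the non-holomorphic part.

\begin{prop}\label{prop:realize}
Let $m\ge5$. Let $a$ be almost totally positive, let $\lambda$ be rational, and let $h\in S_{(m-1)/2}$ have rational coefficients. Then there are data $V_j,C_j,\phi_j$ as in Theorem~\ref{thm:main} such that $\sum_jI(C_j,\phi_j)$ is a rational mock cusp form with non-holomorphic part $R_{a,\lambda}h$.
\end{prop}

\begin{proof}
Decompose $\lambda$ into eigenfunctions for the sign changes at the finite places. The component which is even at every place contributes nothing to \eqref{eq:R}. So we may assume that $\lambda$ is odd at some finite place $v_0$.

By Proposition~\ref{prop:span} we have $h=\sum_jI(c_j,\phi_j')$, with spaces $W_j$ of dimension $m-1$ and rational $\phi'_j\in\Sc_0(W_j)$. Let
\[
V_j=Fe\oplus W_j,\qquad Q(e)=a,\qquad\phi_j=\lambda\otimes\phi_j' .
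\]
Then $V_j$ is of Shimura type, and $\phi_j\in\Sc_0(V_j)$.

Fix $j$ and drop it from the notation. Take $S$ containing $v_0$, and let $T=\sum_\nu n_\nu1_{b_\nu K}$ be as in Proposition~\ref{prop:hecke}. Here $n_\nu\in\Q$, and the $b_\nu$ have trivial components in $S$. Shrink $K_H$ so that $i_1$ and all $i_{b_\nu}$ are defined on the same $Y$, and replace $c$ by its inverse image divided by the degree of the covering. Consider the map
\[
\partial_T=\sum_\nu n_\nu(i_{b_\nu})_*:H_{r-1}(Y,\Q)\longrightarrow H_{r-1}(X,\Q).
\]
It is the transpose of $i_1^*\circ T$.

View $c$ as a functional on $H^{r-1}(Y,\C)$, and let $c^{\mathrm{ex}}$ be its composition with the projection onto the extremal part. This projection commutes with $i_1^*\circ T$, so $\partial_Tc^{\mathrm{ex}}=0$. By Lemma~\ref{lem:harm} for $W$, the cycles $c$ and $c^{\mathrm{ex}}$ agree on all forms $\Theta(g,\phi')$. Hence the cusp forms $I(c,\phi')$ and $I(c^{\mathrm{ex}},\phi')$ are equal.

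We have shown that the equations
\[
\sum_jI(c_j,\phi'_j)=h,\qquad\partial_{T_j}c_j=0\quad\text{for all }j
\]
have a complex solution $(c_j)$. They are linear with rational coefficients, so they have a rational solution. For it, choose rational chains $C_j$ with $\partial C_j=\sum_\nu n_\nu(i_{b_\nu})_*c_j$.

Each $b_\nu\phi_j$ is still odd at $v_0$, so Proposition~\ref{prop:wind} applies. The non-holomorphic part of $I(C_j,\phi_j)$ is
\[
\sum_\nu n_\nu N(c_j,b_\nu\phi_j)=N(c_j,T_j\phi_j)=N(c_j,\phi_j)=R_{a,\lambda}\,I(c_j,\phi_j'),
\]
and the holomorphic part has rational coefficients. The same computation applies to $\omega(g')\phi_j=\omega(g')\lambda\otimes\omega(g')\phi'_j$, since $\omega$ commutes with $T_j$ and with the reflection. So $I(C_j,\phi_j)$ is a rational mock cusp form. Summing over $j$ gives the result.
\end{proof}

Now let $\Phi$ be a rational mock cusp form of weight $m/2$. Apply Proposition~\ref{prop:realize} to each term of its non-holomorphic part, and subtract the resulting series from $\Phi$. What remains is a holomorphic rational mock cusp form, that is, a cusp form with rational coefficients. By Proposition~\ref{prop:span} with $n=m$, it is a sum of series $I(c,\phi)$ for closed rational cycles. This proves Theorem~\ref{thm:main}.\qed

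\section{Indefinite theta functions}\label{sec:indef}

We now prove Theorem~\ref{thm:hyp}. Let $V$, $\Gamma$ and $M$ be as in the introduction, with $V$ indefinite at the first real place. Thus $m=n+1\ge5$ and $r=1$. Let $\overline\Gamma$ be the closure of $\Gamma$ in $G(\A_f)$. If $\phi\in\Sc(V)$ is $\overline\Gamma$-invariant, then the restrictions of $\theta(\tau,\phi)$ and $\alpha_t(\phi)$ to $\Hb^n\times\{1\}$ descend to $M$.

\begin{lemma}\label{lem:H1}
Every harmonic $1$-form on $M$ with rational periods is a rational linear combination of forms $\alpha_t(\phi)$, with $\phi$ rational and $\overline\Gamma$-invariant.
\end{lemma}

\begin{proof}
Since $r=1$, we have $s_0^*U=0$, and $I(c,\phi)$ is a cusp form for every closed cycle $c$. By \eqref{eq:proj} and Lemma~\ref{lem:harm}, $\alpha_t(\phi)$ is the harmonic form dual to $Z(t,\phi)$. By \cite[Theorem 1.5]{BMM}, for $n\ge4$ the space $H^1(M,\Q)$ is spanned by the duals of the hypersurfaces orthogonal to vectors $x\in V$ with $t=Q(x)\gg0$. It remains to see that each of these hypersurfaces is a cycle $Z(t,\phi)$.

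Let $\tilde K\subset\Spin(V)(\A_f)$ be the inverse image of $K$. By strong approximation, its rational points are dense in it. They map onto a subgroup of finite index in $\Gamma$, so $\overline\Gamma x=\Gamma\tilde Kx$. This set is open and compact in the adelic quadric $Q=t$. We can therefore choose a $\overline\Gamma$-invariant characteristic function $\phi\in\Sc(V)$ whose support meets the quadric in $\overline\Gamma x$.

We must check that $V\cap\overline\Gamma x=\Gamma x$. Suppose that $\kappa x\in V$ with $\kappa\in\tilde K$. The spaces $x^\perp$ and $V$ have the same spinor norms, so Witt's theorem gives $\kappa x=\gamma x$ with $\gamma\in\Spin(V)(F)$. Then $\gamma^{-1}\kappa\in\Spin(x^\perp)(\A_f)$. By strong approximation for $\Spin(x^\perp)$, we can multiply $\gamma$ on the right by an element of $\Spin(x^\perp)(F)$ so that it lies in $\tilde K$. Its image then lies in $\Gamma$.
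\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
By Lemma~\ref{lem:H1}, and since we may take disjoint unions, we can assume that $\alpha=\alpha_t(\phi)$. Lift the given path to a path $\ell$ in $\Hb^n$. Its end points are represented by vectors $e$ and $e'=\kappa e$ in $V$, with $\kappa\in\overline\Gamma$. The number $a=Q(e)=Q(e')$ is almost totally positive.

The bundle $\Ec$ is a trivial line bundle. If $\xi$ is its unit coordinate, then $U=d(\rho(\xi)+\frac12\sgn\xi)$. Integrating along $\ell$ gives the indefinite theta function of Zwegers \cite{Zw2,FK}:
\begin{equation}\label{eq:zwegers}
\begin{split}
I(\ell,\phi)={}&\frac12\sum_{x\in V}\phi(x)\big(\sgn(x,e)_1-\sgn(x,e')_1\big)q^{Q(x)}\\
&+N([e'],\phi)-N([e],\phi).
\end{split}
\end{equation}
A vector contributes to the first sum only if it is non-zero and orthogonal to a point of $\ell$. So this sum involves only totally positive exponents, and its coefficients are rational.

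Choose $\gamma\in G(F)$ with $\gamma e=e'$. Then $y=\gamma^{-1}\kappa$ lies in $\SO(W)(\A_f)$, where $W=e^\perp$. Since $\kappa\phi=\phi$, we have
\[
N([e'],\phi)=N([e],\gamma^{-1}\phi)=N([e],y\phi).
\]
Write $\phi=\sum\lambda_i\otimes\phi_i'$ with rational factors. Then the second line of \eqref{eq:zwegers} equals
\[
\sum_iR_{a,\lambda_i}\;\theta_W(\tau,y\phi_i'-\phi_i').
\]
The space $W$ is totally positive definite, and $y\phi'_i-\phi'_i\in\Sc_0(W)$. So these theta series are cusp forms of weight $n/2$ with rational coefficients. The functions $\omega(g')\phi$ are again $\overline\Gamma$-invariant, so all translates of $I(\ell,\phi)$ have the shape \eqref{eq:shape}.

Thus $I(\ell,\phi)$ is a rational mock cusp form of weight $(n+1)/2\ge5/2$. By \eqref{eq:proj}, the $t$-th coefficient of its holomorphic projection is $\int_\ell\alpha$. By Theorem~\ref{thm:intro}, the same coefficient is $\Re\int_C\Omega_t$ on a union of Shimura varieties of dimension $n-1$. These are projective because $F\ne\Q$. The assertion about periods was proved in Section~\ref{ss:shimura}.
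\end{proof}

\section{Shimura varieties and mock theta functions}

In this section $F=\Q$. The holomorphic projection can then be written down, and Theorem~\ref{thm:intro} becomes a statement about explicit series.

\begin{thm}\label{thm:sum}
Let $h=\sum_{l\geq1}a_h(l)q^l$ be a cusp form of weight $n/2\ge2$ with rational coefficients. Let $\lambda:\Z\to\Q$ be odd and periodic, and let $t$ be a positive integer. Put
\[
w_n(\vartheta)=\int_0^\vartheta\sin^{n-2}s\,ds\Big/\int_0^{\pi/2}\sin^{n-2}s\,ds .
\]
Then the number
\[
\Sigma=\sum_{x=1}^\infty\lambda(x)\,a_h(x^2+t)\;w_n\Big(\arctan\frac{\sqrt t}{x}\Big)
\]
is a quotient of periods. Modulo $\Q$, it is an Abel--Jacobi invariant of Heegner divisors on a union of Shimura varieties for $\SO(2,n-1)$.
\end{thm}

\begin{proof}
The factor $w_n$ is $O(x^{1-n})$, and $a_h(l)=O(l^{n/4-\epsilon})$ for some $\epsilon>0$. So the series converges absolutely. View $\lambda$ as a function on $\A_f$ supported on $\widehat\Z$, and let $k=(n+1)/2$. Proposition~\ref{prop:realize} gives a rational mock cusp form $\Phi$ with non-holomorphic part $R_{-1,\lambda}h$. Its coefficient of $q^t$ is
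\[
c(t,v)=c(t)-\sum_{x\ge1}\lambda(x)a_h(x^2+t)\erfc(2x\sqrt{\pi v}).
\]
The form $\Phi$ decays at all cusps and $k>2$. Unfolding against a Poincar\'e series shows that the $t$-th coefficient of $\hol(\Phi)$ is
\[
\frac{(4\pi t)^{k-1}}{\Gamma(k-1)}\int_0^\infty c(t,v)\,e^{-4\pi tv}v^{k-2}\,dv .
\]
With $y_1=\sqrt{4\pi tv}$, the contribution of $\erfc(2x\sqrt{\pi v})$ is
\[
\frac{4}{\sqrt\pi\,\Gamma(k-1)}\iint_{y_1>0,\ y_2>xy_1/\sqrt t}y_1^{\,n-2}e^{-y_1^2-y_2^2}\,dy_1dy_2 .
\]
In polar coordinates this equals $w_n(\arctan(\sqrt t/x))$. So the coefficient is $c(t)-\Sigma$, and the claim follows from Theorem~\ref{thm:intro}.
\end{proof}

For instance, let $a_E(l)$ be the coefficients of the $L$-series of an elliptic curve $E$ over $\Q$. Taking $n=4$ and $t=1$, we find that
\[
\frac1\pi\sum_{x=1}^\infty\Big(\frac{-4}{x}\Big)\,a_E(x^2+1)\Big(\arctan\frac1x-\frac{x}{x^2+1}\Big)
\]
is, modulo $\Q$, an Abel--Jacobi invariant of surfaces in Shimura threefolds.

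Finally, consider Ramanujan's third order mock theta function
\[
f(q)=\sum_{l\ge0}\frac{q^{l^2}}{(1+q)^2\cdots(1+q^l)^2}.
\]
Zwegers \cite{Zw1} showed that $\widehat f=q^{-1/24}f(q)+R_{-1/24,\lambda}$ is modular of weight $1/2$, where $\lambda$ is a rational multiple of the characteristic function of $1+6\widehat\Z$. More precisely, $\widehat f$ is a component of a vector-valued form of full level whose only polar term is $q^{-1/24}$, and whose non-holomorphic parts are of the form \eqref{eq:R}. So, with $\eta$ the Dedekind eta function, $\widehat f\eta^n$ is a rational mock cusp form of weight $(n+1)/2$ for every $n\ge4$.

In \cite[\S5]{BFIL}, products of third order mock theta functions with binary theta series are related to cycle integrals on a Shimura curve. Theorem~\ref{thm:intro} continues this in every dimension from three on. For $n\ge4$, the coefficients of $q^{-1/24}f(q)\eta(\tau)^n$ are winding numbers on Shimura varieties of dimension $n-1$, and the coefficients of $\hol(\widehat f\eta^n)$ are the corresponding relative periods.

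\end{document}
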